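\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{eg}[thm]{Example}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\D}{\mathrm{D}}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Spc}{Spc}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Supp}{Supp}
\title{Strict commutativity and the Hopkins--Neeman theorem for rational ring spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}
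\begin{document}

\begin{abstract}
We compute the Balmer spectrum of every rational commutative ring spectrum, as an explicit space of prime ideals in a strictly commutative model. For finitely presented rational commutative ring spectra we also classify the localizing subcategories and prove the telescope conjecture. No hypothesis is made on homotopy groups. The main step is a version of Neeman's theorem for all commutative DGAs whose underlying graded ring is noetherian.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
A basic question about a category of modules is which objects can be built from which. For a commutative noetherian ring, Hopkins~\cite{Hopkins} and Neeman~\cite{Neeman92} answered it in terms of the Zariski spectrum. Thick subcategories of perfect complexes correspond to specialization closed subsets, localizing subcategories of the derived category correspond to arbitrary subsets, and the telescope conjecture holds. Thomason~\cite{Thomason} extended the first of these statements to all commutative rings.

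The same questions make sense for a commutative ring spectrum $R$, and when $R$ is rational one can hope for an algebraic answer. Mathew~\cite{Mathew17} showed that if $R$ is rational and $\pi_*R$ is noetherian, then thick subcategories are classified by the homogeneous spectrum of $\pi_*R$. As he points out, this hypothesis is not preserved by attaching finitely many cells, and it already fails for some finitely presented $H\Q$-algebras. Without it, $\pi_*R$ can have the wrong spectrum; see Example~\ref{eg:three}. This leaves the problem of finding the analogues of the theorems of Thomason and Neeman for rational ring spectra. We solve it here.

Our starting point is the idea behind Williamson's refinement~\cite{Williamson} of Shipley's algebraicization theorem~\cite{Shipley}. Rationally, one can pass to algebra while keeping both strict commutativity and the tensor product of modules, and cofibrant commutative algebras are cofibrant as modules. A strict model has many ideals which are invisible in homotopy. We divide by one of them, the differential ideal generated by all elements of odd degree. The quotient is an ordinary graded ring and is far from being homotopy invariant. Nevertheless, we show that it controls the whole module category.

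There are three main results. A \emph{cell model} of $R$ is a commutative DGA representing $R$ which is free on a well-ordered set of generators, with the differential of each generator a polynomial in earlier ones. Every rational $R$ has a cell model. We call a homogeneous prime ideal $\p$ of a cell model \emph{invariant} if
\[ d(\p)\subseteq \p \qquad\text{and}\qquad d(\p_{\mathrm{ev}})\subseteq \p^2, \]
where $\p_{\mathrm{ev}}$ is the part of $\p$ in even degrees. The first result is proved in Section~\ref{sec:all}.

\begin{thm}\label{thm:main1}
Let $R$ be any commutative $H\Q$-algebra and let $A$ be a cell model of $R$. The Balmer spectrum of perfect $R$-modules is homeomorphic to the space $\Inv(A)$ of invariant primes of $A$, with the Zariski topology. Hence thick subcategories of perfect $R$-modules correspond bijectively to Thomason subsets of $\Inv(A)$.
\end{thm}

The second result concerns arbitrary modules. Here some finiteness is needed even for ordinary rings~\cite{Neeman00}, and finite presentation turns out to be enough.

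\begin{thm}\label{thm:main2}
Let $k$ be a commutative noetherian $\Q$-algebra and let $R$ be a finitely presented commutative $Hk$-algebra. Then the Balmer spectrum of perfect $R$-modules is noetherian, localizing subcategories of $R$-modules correspond bijectively to its subsets, and the telescope conjecture holds for $R$-modules.
\end{thm}

For example, this applies to the rational cochains on every simply connected space of finite type with finite dimensional rational homotopy. The third result is the algebraic statement behind the other two. It holds in every characteristic, and involves no assumption of formality, connectivity or boundedness. It is proved together with Theorem~\ref{thm:main2} in Section~\ref{sec:neeman}.

\begin{thm}\label{thm:main3}
Let $A$ be a commutative DGA whose underlying graded ring is noetherian. Then the Balmer spectrum of perfect $A$-modules is a topological quotient of the space of homogeneous primes of $A$ which are closed under the differential. Localizing subcategories of $\D(A)$ correspond bijectively to subsets of this quotient, and the telescope conjecture holds for $\D(A)$.
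\end{thm}

\subsection*{Motivation and related work}
Earlier classifications of localizing subcategories for commutative DGAs restrict the homology. Benson--Iyengar--Krause~\cite{BIK} treat formal DGAs with noetherian homology, and Shamir~\cite{Shamir} treats cochains on certain spaces with noetherian cohomology. Shaul--Williamson~\cite{SW} and Alonso--Jerem\'ias--Loureiro~\cite{AJL} treat connective DGAs of finite amplitude. In each case the answer is the spectrum of the homology. In our theorems the homology need not be noetherian, and the answer need not be the spectrum of a ring.

The closest work on thick subcategories is recent. Using the Nullstellensatzian objects of Burklund--Schlank--Yuan~\cite{BSY}, Barthel--Hyslop--Ramzi~\cite[Theorem B]{BHR} showed that every homological prime of a rational commutative ring spectrum comes from a map to a graded field. Hyslop~\cite{Hyslop} used Schur-finiteness to show that in this setting homological primes and Balmer primes agree. Thus the points of the Balmer spectrum were known to be equivalence classes of maps to graded fields. Theorem~\ref{thm:main1} finds a unique representative of each class, by a condition that can be read off from the differential, and it determines the topology. The characteristic zero case of our Proposition~\ref{prop:separate} is a form of Hyslop's theorem; we include a proof because we need it for DGAs which are not rational.

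The passage from Theorem~\ref{thm:cover} to the classification of localizing subcategories follows the pattern of descent developed by Barthel--Heard--Sanders--Zou~\cite{BHSZ}. We argue directly, using Neeman's method of residue fields. The new ingredients are Theorem~\ref{thm:cover}, which provides something to descend from, and the results of Sections~\ref{sec:finite} and~\ref{sec:all}. These last sections use two classical ideas: gauge equivalence of Maurer--Cartan elements~\cite{GM}, and the study of differential ideals through exponentials of derivations~\cite{Seidenberg}.

\subsection*{Outline of the paper}
Section~\ref{sec:prelim} collects background. In Section~\ref{sec:covers} we prove that dividing a noetherian DGA by its odd elements is descendable. Section~\ref{sec:neeman} contains the proofs of Theorems~\ref{thm:main2} and~\ref{thm:main3}. We compute the Balmer spectrum of a finite cell algebra in Section~\ref{sec:finite}. In Section~\ref{sec:all} we remove the finiteness hypothesis and give examples.

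\subsection*{Conventions}
DGAs are $\Z$-graded, with differential of degree $-1$, and are defined over $\Z$ unless we call them rational. Commutative means that $ab=(-1)^{|a||b|}ba$ and that $a^2=0$ for $a$ odd. Elements and ideals are homogeneous, and modules are dg modules. A DGA is \emph{noetherian} if its underlying graded ring is noetherian. An undecorated $\otimes$ is the derived tensor product over the DGA called $A$.

\section{Preliminaries}\label{sec:prelim}
In this section we fix notation and state the results from the literature that we use.

\subsection{Commutative DGAs and graded fields}
Let $A$ be a commutative DGA. We write $\D(A)$ for its derived category, $\Perf(A)$ for the subcategory of perfect modules, and $\Loc(-)$ for the localizing subcategory generated by a class of objects. Since $A$ generates, localizing subcategories of $\D(A)$ and thick subcategories of $\Perf(A)$ are tensor ideals.

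A \emph{graded field} is a nonzero commutative graded ring, concentrated in even degrees, in which every nonzero homogeneous element is invertible. We give it the zero differential. If $A\to K$ is a map to a graded field, then $K\otimes M$ is a sum of shifts of $K$ for every $M\in\D(A)$. In particular $K\otimes M\otimes N=0$ if and only if $K\otimes M=0$ or $K\otimes N=0$.

Let $I(A)$ be the ideal generated by the odd elements of $A$ and their differentials. It is closed under $d$, and $A/I(A)$ is concentrated in even degrees. Every prime of $A$ contains the odd elements, so a prime is closed under $d$ if and only if it contains $I(A)$. We call such primes \emph{dg primes}. They form the homogeneous spectrum
\[ Z(A)=\Spec^h(A/I(A)). \]
A dg prime $\q$ gives a map of DGAs $A\to\kappa(\q)$ to the graded field of fractions of $A/\q$.

\begin{lem}\label{lem:null}
A commutative DGA $A$ with nonzero homology admits a map to a graded field.
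\end{lem}
\begin{proof}
If it does not, then $Z(A)$ is empty and $I(A)=A$. The ideal generated by the odd elements consists of nilpotent elements, and modulo this ideal we can write $1=\sum b_j\,d\theta_j$ with $b_j$ even and $\theta_j$ odd. Put $\theta=\sum b_j\theta_j$. Then $d\theta$ differs from $1$ by a nilpotent element, so it is a unit. Its inverse is a cycle, and so $1=d((d\theta)^{-1}\theta)$ is a boundary.
\end{proof}

\subsection{Rational ring spectra}
We use algebraicization in the following form. It builds on~\cite{Shipley,RS}; see also~\cite[\S 7.1.4]{HA}.

\begin{thm}[{\cite[1.2, 1.3]{Williamson}}]\label{thm:alg}
The homotopy theories of commutative $H\Q$-algebras and of commutative rational DGAs are equivalent. If $A$ corresponds to $R$, then the homotopy category of $R$-modules is equivalent to $\D(A)$ as a tensor triangulated category.
\end{thm}

A \emph{cell extension} of a commutative rational DGA $C$ is a free graded commutative extension $C[v_\alpha]$ on a well-ordered set of generators, such that $dv_\alpha$ lies in the subalgebra generated by $C$ and the earlier generators. It is \emph{finite} if there are finitely many generators. A \emph{cell algebra} is a cell extension of $\Q$.

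Commutative rational DGAs form a model category whose weak equivalences are the quasi-isomorphisms and whose fibrations are the surjections~\cite{Hinich}. Cell extensions are cofibrations, and every map factors as a cell extension followed by a quasi-isomorphism. A cell extension of $C$ is cofibrant as a $C$-module, see~\cite[2.7]{Williamson}. The DGA $C[s,ds]$, with $|s|=0$, is a path object for $C$ via evaluation at $s=0$ and $s=1$.

A commutative $Hk$-algebra is \emph{finitely presented} if it is a compact object in commutative $Hk$-algebras. Its model is then a homotopy retract of a finite cell extension of $k$, by~\cite[2.2]{TV}.

\subsection{Support and stratification}
We write $\Spc(A)$ for the Balmer spectrum of $\Perf(A)$. Its points are the prime thick tensor ideals $P$. The sets $\Supp X=\{P : X\notin P\}$, for $X$ perfect, form a basis of closed sets. A subset is \emph{Thomason} if it is a union of closed sets with quasi-compact complements, or equivalently a union of sets $\Supp X$. Thick subcategories of $\Perf(A)$ correspond bijectively to Thomason subsets~\cite{Balmer}. We also use the fact that if $X$ and $Y$ are perfect and $X\in\Loc(Y)$, then $X$ lies in the thick subcategory generated by $Y$~\cite[2.2]{Neeman92b}.

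For each Thomason subset $V$ there is a triangle $e_V\to A\to f_V$. Here $e_V$ lies in the localizing subcategory generated by the perfect $X$ with $\Supp X\subseteq V$, and $f_V\otimes X=0$ for all such $X$. Suppose that $\Spc(A)$ is noetherian. Then each point can be written as $\{P\}=V\setminus V'$ with $V$ and $V'$ Thomason. Following Balmer--Favi~\cite{BF}, put $g(P)=e_V\otimes f_{V'}$ and
\[ \Supp M=\{P : g(P)\otimes M\neq 0\} \]
for $M\in\D(A)$. One says that $\D(A)$ is \emph{stratified} if $\Supp$ gives a bijection from localizing subcategories to subsets of $\Spc(A)$.

A localizing subcategory is \emph{smashing} if it is the kernel of a Bousfield localization which preserves sums. The \emph{telescope conjecture} for $\D(A)$ asserts that every smashing subcategory is generated by perfect modules.

\begin{thm}[{\cite[9.11]{BHS}}]\label{thm:BHS}
If $\Spc(A)$ is noetherian and $\D(A)$ is stratified, then the telescope conjecture holds for $\D(A)$.
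\end{thm}

\section{Even covers}\label{sec:covers}
In this section we show that a noetherian DGA can be finitely built from modules over an ordinary graded ring. The following definition is a special case of descendability in the sense of Mathew~\cite[\S 3]{Mathew16}.

\begin{defn}
A map of commutative DGAs $A\to B$ is an \emph{even cover} if $B$ is noetherian and concentrated in even degrees, and $A$ lies in the thick subcategory of $\D(A)$ generated by the $B$-modules.
\end{defn}

Tensoring with $M\in\D(A)$ shows that $M$ then lies in the thick subcategory generated by the objects $T\otimes M$, where $T$ runs through the $B$-modules. These objects are again $B$-modules.

\begin{lem}\label{lem:key}
Let $A$ be a noetherian commutative DGA and let $\theta\in A$ be odd. Then $A$ lies in the thick subcategory of $\D(A)$ generated by the modules over $A/(\theta,d\theta)$.
\end{lem}
\begin{proof}
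The element $y=d\theta$ is an even cycle, so each $y^nA$ is a dg ideal. As $A$ is noetherian, there is an $N$ such that $y^N$ and $y^{N+1}$ have the same annihilator. Multiplication by $y$ is then a bijection $y^NA\to y^{N+1}A$. Its inverse $\sigma$ is $A$-linear and commutes with $d$. Define an $A$-linear map of degree one by
\[ h\colon y^{N+1}A\to A,\qquad h(z)=\theta\,\sigma(z). \]
We have
\[ dh(z)+h(dz)=y\,\sigma(z)-\theta\,d\sigma(z)+\theta\,\sigma(dz)=z. \]
So the inclusion $y^{N+1}A\to A$ is null-homotopic, and $A$ is a retract of $A/y^{N+1}A$ in $\D(A)$.

The module $A/y^{N+1}A$ has a finite filtration whose quotients $y^iA/y^{i+1}A$ are killed by $y$. If $M$ is any module killed by $y$, then $\theta M$ is a dg submodule. Since $\theta^2=0$, both $\theta M$ and $M/\theta M$ are modules over $A/(\theta,y)$. The result follows.
\end{proof}

\begin{thm}\label{thm:cover}
If $A$ is a noetherian commutative DGA, then $A\to A/I(A)$ is an even cover.
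\end{thm}
\begin{proof}
Choose odd elements $\theta_1,\dots,\theta_r$ which generate the same ideal as all the odd elements, and put $A_i=A/(\theta_1,d\theta_1,\dots,\theta_i,d\theta_i)$. The kernel of $A\to A_r$ is a dg ideal containing the odd elements, so it equals $I(A)$. By Lemma~\ref{lem:key}, $A_i$ lies in the thick subcategory of $\D(A_i)$ generated by the $A_{i+1}$-modules. Tensoring over $A_i$ shows that the same is true of every $A_i$-module. Now use induction on $i$.
\end{proof}

\begin{cor}\label{cor:fp}
Let $k$ be a commutative noetherian $\Q$-algebra. Every finitely presented commutative $Hk$-algebra has a model which admits an even cover.
\end{cor}
\begin{proof}
Take a model $A$ which is a cell extension of $k$. There are a finite cell extension $A'$ of $k$ and maps $A\to A'\to A$ whose composite is a quasi-isomorphism. Thus $A$ is a retract of $A'$ in $\D(A)$. The DGA $A'$ is noetherian by Hilbert's basis theorem, so $A\to A'\to A'/I(A')$ is an even cover by Theorem~\ref{thm:cover}.
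\end{proof}

\begin{eg}\label{eg:bounded}
Suppose that $A$ is concentrated in non-negative degrees, has bounded homology, and that $H_0A$ is noetherian. The Postnikov filtration shows that $A\to H_0A$ is a surjective even cover. So the next section also applies in the noetherian setting of~\cite{SW}.
\end{eg}

\section{Neeman's theorem in the differential graded setting}\label{sec:neeman}
In this section we classify localizing subcategories in the presence of an even cover. Throughout, we fix an even cover $A\to B$ and assume that \emph{either $A$ is rational or $A\to B$ is surjective}. The identity of $B$ is such a cover, so all the results may also be applied to $\D(B)$.

\subsection{Residue fields}
For $\q\in\Spec^hB$ we regard the graded residue field $\kappa(\q)$ as an $A$-algebra. For $M\in\D(A)$ we put
\[ \supp M=\{\q\in\Spec^hB : \kappa(\q)\otimes M\neq0\}. \]

\begin{prop}\label{prop:generate}
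For every $M\in\D(A)$ we have $\Loc(M)=\Loc(\kappa(\q):\q\in\supp M)$. In particular, $M=0$ if $\supp M$ is empty.
\end{prop}
\begin{proof}
We first show, following~\cite{Neeman92}, that the localizing subcategory $\mathcal L$ of $\D(B)$ generated by all the $\kappa(\q)$ contains $B$. If not, choose an ideal $J$ maximal such that $B/J\notin\mathcal L$. Every module over a proper quotient of $B/J$ lies in $\mathcal L$.

Suppose that $ab\in J$ with $a,b\notin J$. Then $a(B/J)$ is killed by $b$ and the quotient by it is killed by $a$, so $B/J\in\mathcal L$. Hence $J$ must be prime. But then $\kappa(J)/(B/J)$ is a filtered union of modules over proper quotients of $B/J$, and again $B/J\in\mathcal L$. This is a contradiction.

Therefore $\mathcal L=\D(B)$. Since $A\to B$ is an even cover, the $\kappa(\q)$ also generate $\D(A)$. Tensoring with $M$ gives $\Loc(M)=\Loc(\kappa(\q)\otimes M:\q\in\Spec^hB)$. Finally, $\kappa(\q)\otimes M$ is a sum of shifts of $\kappa(\q)$.
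\end{proof}

We write $\q\sim\q'$ if $\kappa(\q)\otimes\kappa(\q')\neq0$. By Proposition~\ref{prop:generate}, this holds if and only if $\Loc(\kappa(\q))=\Loc(\kappa(\q'))$, so it is an equivalence relation. We call a union of equivalence classes \emph{saturated}. Every support is saturated, and $\supp\kappa(\q)$ is the class of $\q$.

\begin{lem}\label{lem:closed}
If $X$ is perfect, then $\supp X$ is closed.
\end{lem}
\begin{proof}
The $B$-module $N=B\otimes X$ is perfect, so $H_*N$ is finitely generated. It suffices to show that $\q\in\supp X$ if and only if $(H_*N)_\q\neq0$. The forward implication is clear.

Conversely, let $C$ be the Koszul complex over the homogeneous localization $B_\q$ on a finite set of generators of $\q$. If $(H_*N)_\q\neq0$, then repeated use of Nakayama's lemma gives $C\otimes_BN\neq0$. The support of $C$ as a $B$-module is $\{\q\}$, so $C\in\Loc(\kappa(\q))$ in $\D(B)$. Hence $\kappa(\q)\otimes_BN\neq0$.
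\end{proof}

We therefore have a continuous map
\[ \varphi\colon\Spec^hB\to\Spc(A),\qquad \varphi(\q)=\{X\in\Perf(A):\kappa(\q)\otimes X=0\}, \]
with $\varphi^{-1}(\Supp X)=\supp X$ for perfect $X$.

\subsection{Separating points}
We next determine the fibres of $\varphi$. In characteristic zero we cut out summands of tensor powers by averaging over the symmetric group; compare~\cite[6.2]{Williamson} and~\cite{Hyslop}.

For a partition $\lambda$ of $n$, let $e_\lambda\in\Q[\Sigma_n]$ be the corresponding central idempotent. Note that $n!\,e_\lambda$ has integer coefficients. Let $W$ be a graded vector space in characteristic zero with $a$ even and $b$ odd basis elements. Then $e_\lambda$ acts as zero on $W^{\otimes n}$ if and only if $\lambda_{a+1}\geq b+1$, see~\cite[1.9]{Deligne}.

\begin{prop}\label{prop:separate}
We have $\varphi(\q)=\varphi(\q')$ if and only if $\q\sim\q'$.
\end{prop}
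\begin{proof}
Equivalent primes have the same image because supports are saturated. So put $K=\kappa(\q)$ and $K'=\kappa(\q')$, and suppose that $K\otimes K'=0$. We need a perfect module which is killed by exactly one of $K$ and $K'$. If the two fields have different characteristics, the cone of multiplication by a suitable prime number will do.

Suppose that both have characteristic $p>0$. Then $A\to B$ is surjective. Since $\q\neq\q'$, there is an even $x\in A$ whose image lies in exactly one of them. Adjoin an exterior generator $\epsilon$ of degree one with $d\epsilon=p$. The $A$-module $A[\epsilon]$ is perfect, and
\[ z=x^p-\epsilon\,x^{p-1}dx \]
is a cycle because $(dx)^2=0$. On $K\otimes A[\epsilon]$ and $K'\otimes A[\epsilon]$ it acts as $x^p$. So the cone of $z$ on $A[\epsilon]$ is as required.

Suppose finally that both have characteristic zero. Let $F$ be the fibre of $A\to K'$. The map $K\otimes F\to K$ is an isomorphism, and $F$ is a filtered homotopy colimit of perfect modules. Hence there is a perfect $Y$ and a map $f\colon Y\to F\to A$ such that $K\otimes f$ is surjective on homology. On the other hand $K'\otimes f=0$, since $Y\to A\to K'$ is null. Let $X$ be the cone of $f$. Writing $\dim$ for the dimension of homology over the relevant graded field, we get
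\[ \dim(K\otimes X)=\dim(K\otimes Y)-1,\qquad \dim(K'\otimes X)=\dim(K'\otimes Y)+1. \]
So one of $X$ and $Y$, call it $T$, has different dimensions over $K$ and $K'$.

Let $(a,b)$ and $(a',b')$ be the numbers of even and odd basis elements in the homology of $K\otimes T$ and $K'\otimes T$. After exchanging $K$ and $K'$ if necessary, we have $a'>a$ or $b'>b$. Let $\lambda$ be the partition with $a+1$ parts equal to $b+1$, and put $n=(a+1)(b+1)$. Then $e_\lambda$ acts as zero on the homology of $K\otimes T^{\otimes n}$, but not on that of $K'\otimes T^{\otimes n}$. The cone of the endomorphism $n!\,(1-e_\lambda)$ of $T^{\otimes n}$ is therefore killed by $K$ and not by $K'$.
\end{proof}

\subsection{The classification}
We can now put these results together.

\begin{thm}\label{thm:strat}
The map $\varphi$ is surjective and $\Spc(A)$ is noetherian. The category $\D(A)$ is stratified, and the telescope conjecture holds for it.
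\end{thm}
\begin{proof}
Let $P\in\Spc(A)$. Consider the sets $\supp X\setminus\supp Y$, where $X$ and $Y$ are perfect with $X\notin P$ and $Y\in P$. They are constructible by Lemma~\ref{lem:closed}. They are closed under finite intersections, as one sees by tensoring the $X$ and adding the $Y$. None of them is empty: otherwise $X\in\Loc(Y)$ by Proposition~\ref{prop:generate}, so that $X$ lies in the thick subcategory generated by $Y$, and hence in $P$. The constructible topology on $\Spec^hB$ is compact, so these sets have a common point $\q$. Then $\varphi(\q)=P$. Thus $\Spc(A)$ is a continuous image of a noetherian space, and is noetherian.

By Proposition~\ref{prop:generate}, every localizing subcategory is generated by the $\kappa(\q)$ with $\q$ in the union of the supports of its objects. If $W$ is saturated, then this union for $\Loc(\kappa(\q):\q\in W)$ is $W$. So $\supp$ is a bijection from localizing subcategories to saturated subsets. By Proposition~\ref{prop:separate} and surjectivity, $\varphi$ identifies saturated subsets with subsets of $\Spc(A)$.

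To deduce stratification, we check that $\Supp M=\varphi(\supp M)$. Let $V$ be a Thomason subset. If $\varphi(\q)\notin V$, then $\kappa(\q)\otimes e_V=0$. If $\varphi(\q)\in V$, then $\kappa(\q)\in\Loc(X)$ for some perfect $X$ with $\Supp X\subseteq V$, so $\kappa(\q)\otimes f_V=0$. It follows that $\supp g(P)=\varphi^{-1}(P)$. Hence $\supp(g(P)\otimes M)=\varphi^{-1}(P)\cap\supp M$, and the claim follows from Proposition~\ref{prop:generate}. The telescope conjecture now holds by Theorem~\ref{thm:BHS}.
\end{proof}

It remains to identify the topology.

\begin{prop}\label{prop:quotient}
Every closed saturated subset $W\subseteq\Spec^hB$ is the support of a perfect $A$-module. Consequently $\varphi$ induces a homeomorphism $(\Spec^hB)/{\sim}\to\Spc(A)$.
\end{prop}
\begin{proof}
Put $\mathcal L=\Loc(\kappa(\q):\q\in W)$ and $\mathcal M=\Loc(\kappa(\q):\q\notin W)$. We claim that $\Hom(\mathcal L,\mathcal M)=0$. Let $\q\in W$ and $N\in\mathcal M$. Since $A\to B$ is an even cover, it is enough to show that the graded group
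\[ \Hom^*_{\D(A)}(\kappa(\q),T\otimes N)\cong\Hom^*_{\D(B)}(B\otimes\kappa(\q),T\otimes N) \]
vanishes for every $B$-module $T$.

Let $C$ be the Koszul complex over $B$ on generators of an ideal defining $W$. It is perfect, self-dual up to a shift, and has support $W$. Since $W$ is saturated, the $B$-module $B\otimes\kappa(\q)$ has support in $W$, so it lies in $\Loc(C)$. The $B$-module $T\otimes N$ has support in $\supp N$, which is disjoint from $W$. Hence $C\otimes_B(T\otimes N)=0$, and so $\Hom^*_{\D(B)}(C,T\otimes N)=0$. This proves the claim.

By the claim, the objects $M$ which fit into a triangle $L\to M\to N$ with $L\in\mathcal L$ and $N\in\mathcal M$ form a localizing subcategory. It contains every $\kappa(\q)$, so it is all of $\D(A)$. Thus $\mathcal L$ is the kernel of a Bousfield localization whose local objects form $\mathcal M$. As $\mathcal M$ is closed under sums, $\mathcal L$ is smashing.

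By Theorem~\ref{thm:strat}, $\mathcal L$ is generated by perfect modules, so $W$ is a union of supports of perfect modules. These supports are closed, and $W$ has finitely many irreducible components. Hence finitely many of them cover $W$, and we take the sum of the corresponding modules.
\end{proof}

Theorem~\ref{thm:main3} follows by applying Theorem~\ref{thm:strat} and Proposition~\ref{prop:quotient} to the surjective even cover of Theorem~\ref{thm:cover}. Theorem~\ref{thm:main2} follows from Theorem~\ref{thm:alg}, Corollary~\ref{cor:fp} and Theorem~\ref{thm:strat}.

\section{Invariant primes}\label{sec:finite}
In this section we show that for a finite cell algebra, each equivalence class of dg primes contains exactly one invariant prime.

Let $A$ be any cell algebra. For an odd generator $\theta$, let $\partial_\theta$ be the odd derivation which sends $\theta$ to $1$ and the other generators to $0$. Put
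\[ \xi_\theta=d\,\partial_\theta+\partial_\theta\,d. \]
This is an even derivation of degree $-|\theta|-1$ which commutes with $d$. For each generator $v$, the element $\xi_\theta(v)=\partial_\theta(dv)$ is a polynomial in earlier generators. By induction along the well-ordering, $\xi_\theta$ is locally nilpotent.

\begin{lem}\label{lem:criterion}
A dg prime $\p$ of a cell algebra is invariant if and only if $\xi_\theta(\p)\subseteq\p$ for every odd generator $\theta$.
\end{lem}
\begin{proof}
The prime $\p$ contains all odd elements and all boundaries. So only even elements $a\in\p$ matter, and for these $\xi_\theta(a)\equiv\partial_\theta(da)$ modulo $\p$. If $da\in\p^2$, then $\partial_\theta(da)\in\p$ by the Leibniz rule.

For the converse, write $da=\sum_\theta\theta c_\theta+r$. Here each $c_\theta$ is a polynomial in the even generators, and each monomial of $r$ contains at least three odd generators. Then $r\in\p^2$ and $c_\theta\equiv\partial_\theta(da)$ modulo $\p$. So if $\xi_\theta(a)\in\p$ for all $\theta$, then $da\in\p^2$.
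\end{proof}

For the rest of the section $A$ is a finite cell algebra. We apply Section~\ref{sec:neeman} to the even cover $A\to A/I(A)$, so that $\sim$ is an equivalence relation on $Z(A)$.

\begin{prop}\label{prop:exist}
Let $\q$ be a dg prime of $A$.
\begin{itemize}
\item[(i)] For each odd generator $\theta$, the ideal $\q_\theta=\{a:\xi_\theta^n(a)\in\q\text{ for all }n\geq0\}$ is a dg prime, and $\q_\theta\sim\q$.
\item[(ii)] The prime $\q$ is equivalent to an invariant prime.
\end{itemize}
\end{prop}
\begin{proof}
Write $\xi=\xi_\theta$ and $\partial=\partial_\theta$, and let $\gamma\colon A\to\kappa(\q)$ be the canonical map. Let $t$ be a polynomial variable of degree $|\theta|+1$, and let $K$ be the graded field of fractions of $\kappa(\q)[t]$. Since $\xi$ is locally nilpotent, $a\mapsto a_s=\exp(st\xi)(a)$ is a ring map $A\to A[s,t]$. We extend $\gamma$, $\partial$ and $d$ linearly in $s$ and $t$, and define
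\[ H\colon A\to K[s,ds],\qquad H(a)=\gamma(a_s)+ds\cdot t\,\gamma(\partial a_s). \]
This is multiplicative because $\partial$ is an odd derivation. Since $\gamma d=0$ and $\xi$ commutes with $d$, we have
\[ H(da)=ds\cdot t\,\gamma(\partial d a_s)=ds\cdot t\,\gamma(\xi a_s)=dH(a). \]
So $H$ is a map of DGAs.

Evaluation at $s=0$ gives a map $A\to K$ with kernel $\q$. Evaluation at $s=1$ gives the map $a\mapsto\sum_n t^n\gamma(\xi^na)/n!$, whose kernel is $\q_\theta$. In particular $\q_\theta$ is a dg prime. Both evaluations $K[s,ds]\to K$ are quasi-isomorphisms, so the two $A$-module structures on $K$ are isomorphic in $\D(A)$. One is a nonzero sum of shifts of $\kappa(\q)$ and the other of $\kappa(\q_\theta)$. This proves (i).

If $\q$ is not invariant, then $\q_\theta$ is strictly contained in $\q$ for some $\theta$, by Lemma~\ref{lem:criterion}. The ring $A/I(A)$ is finitely generated over $\Q$ and so has finite Krull dimension. Hence repeating this step ends at an invariant prime, which proves (ii).
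\end{proof}

The proof of uniqueness uses the cofibrancy of commutative algebras as modules. It lets us represent the derived tensor product of two residue fields by a strict algebra which receives a map from a cylinder object.

\begin{prop}\label{prop:unique}
Let $\p$ be an invariant prime of $A$, and let $\q\sim\q'$ be dg primes. If $\p\subseteq\q$ then $\p\subseteq\q'$. In particular, equivalent invariant primes are equal.
\end{prop}
\begin{proof}
Put $A^e=A\otimes_\Q A$, and factor the multiplication as a cell extension $A^e\to E$ followed by a quasi-isomorphism $E\to A$. Since $E$ is a cofibrant $A^e$-module, the underived tensor product
\[ \bigl(\kappa(\q)\otimes_\Q\kappa(\q')\bigr)\otimes_{A^e}E \]
is a commutative DGA which computes $\kappa(\q)\otimes\kappa(\q')$. Its homology is nonzero, so it maps to a graded field $K$ by Lemma~\ref{lem:null}.

As $E$ is a cylinder object for $A$, the resulting map $E\to K$ is a left homotopy between two maps $A\to K$ with kernels $\q$ and $\q'$. Now $A$ is cofibrant and $K$ is fibrant, so there is also a right homotopy $H\colon A\to K[s,ds]$ between them.

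Write $H(a)=h(a)+ds\cdot g(a)$ with $h(a),g(a)\in K[s]$. Then $h$ is a ring map which vanishes on odd elements, and
\[ g(ab)=g(a)h(b)+(-1)^{|a|}h(a)g(b),\qquad g(da)=\frac{\partial}{\partial s}h(a). \]
Let $\fa\subseteq K[s]$ be the ideal generated by $h(\p)$. The first formula gives $g(\p^2)\subseteq\fa$. Since $d(\p_{\mathrm{ev}})\subseteq\p^2$, the second formula shows that $\fa$ is closed under $\partial/\partial s$.

If $\fa$ were nonzero, then repeatedly differentiating a nonzero homogeneous element would produce a unit in $\fa$, because $K$ has characteristic zero. But $\p\subseteq\q$, so every element of $\fa$ vanishes at $s=0$. Therefore $\fa=0$, and evaluating at $s=1$ gives $\p\subseteq\q'$.
\end{proof}

\begin{thm}\label{thm:finite}
If $A$ is a finite cell algebra, then $\varphi$ restricts to a homeomorphism $\Inv(A)\to\Spc(A)$.
\end{thm}
\begin{proof}
It is a continuous bijection by Theorem~\ref{thm:strat} and Propositions~\ref{prop:separate}, \ref{prop:exist} and~\ref{prop:unique}. Let $C\subseteq\Inv(A)$ be closed and nonempty, and let $\fa$ be the intersection of the primes in $C$. Let $W\subseteq Z(A)$ be the closed set defined by $\fa$, so that $C=W\cap\Inv(A)$.

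The ideal $\fa$ contains $I(A)$ and is preserved by every $\xi_\theta$. So if $\q$ is a minimal prime over $\fa$, then $\fa\subseteq\q_\theta\subseteq\q$, and hence $\q_\theta=\q$ for all $\theta$. Thus the minimal primes over $\fa$ are invariant, and $W$ is saturated by Proposition~\ref{prop:unique}. By Proposition~\ref{prop:quotient} we have $W=\supp X$ for some perfect $X$. Therefore $\varphi(C)=\Supp X$ is closed.
\end{proof}

\section{Extension to all rational commutative ring spectra}\label{sec:all}
In this section we deduce Theorem~\ref{thm:main1} by approximating a cell algebra by finite ones, and then work out some examples. For any cell algebra $A$, the formula $\varphi(\p)=\{X:\kappa(\p)\otimes X=0\}$ still defines a function $\Inv(A)\to\Spc(A)$. By Theorem~\ref{thm:alg}, it suffices to prove the following.

\begin{thm}
For every cell algebra $A$, the map $\varphi\colon\Inv(A)\to\Spc(A)$ is a homeomorphism.
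\end{thm}
\begin{proof}
Consider the finite sets $S$ of generators such that the subalgebra $A_S$ which they generate is closed under $d$. Each $A_S$ is a finite cell algebra. By induction along the well-ordering, every generator lies in some $S$, so $A$ is the filtered union of the $A_S$.

It follows that $Z(A)=\varprojlim Z(A_S)$ as topological spaces. The derivation $\xi_\theta$ restricts to the corresponding derivation of $A_S$ if $\theta\in S$, and to zero otherwise. So Lemma~\ref{lem:criterion} gives
\[ \Inv(A)=\varprojlim\Inv(A_S). \]
The maps $\varphi$ are compatible with restriction to $A_S$, since $\kappa(\p\cap A_S)\to\kappa(\p)$ is an extension of graded fields.

Any perfect $A$-module $X$ is a retract of a semifree module with a finite basis. Taking the cone of the complementary idempotent shows that $X\oplus\Sigma X$ is isomorphic to such a module. Its differential involves only finitely many elements of $A$, so $X\oplus\Sigma X$ is extended from a perfect $A_S$-module for some $S$. Hence a point of $\Spc(A)$ is determined by its images in the spaces $\Spc(A_S)$, and the topology on $\Spc(A)$ is generated by the maps to these spaces. In other words, the second map in
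\[ \varprojlim\Inv(A_S)=\Inv(A)\xrightarrow{\ \varphi\ }\Spc(A)\longrightarrow\varprojlim\Spc(A_S) \]
is an embedding. The composite is a homeomorphism by Theorem~\ref{thm:finite}, so both maps are homeomorphisms.
\end{proof}

The Sullivan minimal model~\cite{Sullivan} of a simply connected space of finite type is a cell model of its rational cochains, and its generators are dual to a basis of the rational homotopy groups. Theorems~\ref{thm:main1} and~\ref{thm:main2} therefore give the following.

\begin{cor}
Let $X$ be a simply connected space of finite type with minimal model $A$. Thick subcategories of perfect $C^*(X;\Q)$-modules correspond to Thomason subsets of $\Inv(A)$. If $\pi_*(X)\otimes\Q$ is finite dimensional, then localizing subcategories of $C^*(X;\Q)$-modules correspond to arbitrary subsets of $\Inv(A)$, and the telescope conjecture holds.
\end{cor}

\begin{eg}\label{eg:three}
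Let $A=\Q[x,\theta,y]$ with generators in degrees $-2$, $-3$ and $-4$, and with $dx=d\theta=0$ and $dy=x\theta$. This is the minimal model of a simply connected space. Its homology $\Q[x]\oplus\theta\,\Q[y]$ is not noetherian and has two homogeneous primes.

On the other hand $A/I(A)=\Q[x,y]$, and $\xi_\theta$ acts on it as $x\,\partial/\partial y$. A nonzero homogeneous prime of $\Q[x,y]$ which is preserved by this derivation must contain $x$. So there are three invariant primes,
\[ (\theta)\subset(\theta,x)\subset(\theta,x,y). \]
Hence $\Perf(A)$ has four thick subcategories and $\D(A)$ has eight localizing subcategories. Support defined using the homology of $A$ cannot classify either.
\end{eg}

\begin{eg}
Let $A=\Q[x,y,\eta,a,b,\theta]$, where $x,y,a,b$ have degree $0$, $|\eta|=-1$ and $|\theta|=1$. Let $x$, $y$ and $\eta$ be cycles, and put
\[ da=-y\eta,\qquad db=x\eta,\qquad d\theta=ax+by-1. \]
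Then $Z(A)$ is the scheme $SL_2$. The derivation $\xi_\theta$ acts trivially on it, and $\xi_\eta$ generates the translation action of a unipotent subgroup $\mathbb G_a$. Hence $\Spc(A)$ is the underlying space of the punctured plane $SL_2/\mathbb G_a$. Compare the non-noetherian examples in~\cite[\S 8]{Mathew17}.
\end{eg}

\begin{rem}
The description by invariant primes needs a cell model, and not only a model which is free as a graded algebra. Take $A=\Q[x,\theta]$ with $|x|=0$, $|\theta|=-1$, $dx=x\theta$ and $d\theta=0$. Both $(\theta)$ and $(\theta,x)$ satisfy the conditions defining invariance. However $A$ is quasi-isomorphic to $\Q[\theta]$, whose Balmer spectrum is a point. Theorem~\ref{thm:main3} still applies to this DGA.
\end{rem}

\begin{thebibliography}{99}
\bibitem{AJL} L.~Alonso, A.~Jerem\'ias and E.~Loureiro, Colocalizing subcategories on differentially graded algebras, arXiv:2606.09398.
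\bibitem{Balmer} P.~Balmer, The spectrum of prime ideals in tensor triangulated categories, \emph{J. Reine Angew. Math.} 588 (2005).
\bibitem{BF} P.~Balmer and G.~Favi, Generalized tensor idempotents and the telescope conjecture, \emph{Proc. Lond. Math. Soc.} 102 (2011).
\bibitem{BHS} T.~Barthel, D.~Heard and B.~Sanders, Stratification in tensor triangular geometry with applications to spectral Mackey functors, \emph{Camb. J. Math.} 11 (2023).
\bibitem{BHSZ} T.~Barthel, D.~Heard, B.~Sanders and C.~Zou, Homological stratification and descent, arXiv:2412.13956.
\bibitem{BHR} T.~Barthel, L.~Hyslop and M.~Ramzi, Geometric points in tensor triangular geometry, arXiv:2603.25664.
\bibitem{BIK} D.~Benson, S.~B.~Iyengar and H.~Krause, Stratifying triangulated categories, \emph{J. Topol.} 4 (2011).
\bibitem{BSY} R.~Burklund, T.~M.~Schlank and A.~Yuan, The chromatic Nullstellensatz, arXiv:2207.09929.
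\bibitem{Deligne} P.~Deligne, Cat\'egories tensorielles, \emph{Mosc. Math. J.} 2 (2002).
\bibitem{GM} W.~M.~Goldman and J.~J.~Millson, The deformation theory of representations of fundamental groups of compact K\"ahler manifolds, \emph{Publ. Math. IH\'ES} 67 (1988).
\bibitem{Hinich} V.~Hinich, Homological algebra of homotopy algebras, \emph{Comm. Algebra} 25 (1997).
\bibitem{Hopkins} M.~J.~Hopkins, Global methods in homotopy theory, in \emph{Homotopy theory (Durham, 1985)}, London Math. Soc. Lecture Note Ser. 117, 1987.
\bibitem{Hyslop} L.~Hyslop, A nilpotence theorem for rational rigid 2-rings of moderate growth, arXiv:2605.24637.
\bibitem{HA} J.~Lurie, \emph{Higher Algebra}, 2017.
\bibitem{Mathew16} A.~Mathew, The Galois group of a stable homotopy theory, \emph{Adv. Math.} 291 (2016).
\bibitem{Mathew17} A.~Mathew, Residue fields for a class of rational $\mathbf E_\infty$-rings and applications, \emph{J. Pure Appl. Algebra} 221 (2017).
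\bibitem{Neeman92} A.~Neeman, The chromatic tower for $D(R)$, \emph{Topology} 31 (1992).
\bibitem{Neeman92b} A.~Neeman, The connection between the $K$-theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel, \emph{Ann. Sci. \'Ecole Norm. Sup.} 25 (1992).
\bibitem{Neeman00} A.~Neeman, Oddball Bousfield classes, \emph{Topology} 39 (2000).
\bibitem{RS} B.~Richter and B.~Shipley, An algebraic model for commutative $H\Z$-algebras, \emph{Algebr. Geom. Topol.} 17 (2017).
\bibitem{Seidenberg} A.~Seidenberg, Differential ideals in rings of finitely generated type, \emph{Amer. J. Math.} 89 (1967).
\bibitem{Shamir} S.~Shamir, Stratifying derived categories of cochains on certain spaces, \emph{Math. Z.} 272 (2012).
\bibitem{SW} L.~Shaul and J.~Williamson, Lifting (co)stratifications between tensor triangulated categories, \emph{Israel J. Math.} 261 (2024).
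\bibitem{Shipley} B.~Shipley, $H\Z$-algebra spectra are differential graded algebras, \emph{Amer. J. Math.} 129 (2007).
\bibitem{Sullivan} D.~Sullivan, Infinitesimal computations in topology, \emph{Publ. Math. IH\'ES} 47 (1977).
\bibitem{Thomason} R.~W.~Thomason, The classification of triangulated subcategories, \emph{Compositio Math.} 105 (1997).
\bibitem{TV} B.~To\"en and M.~Vaqui\'e, Moduli of objects in dg-categories, \emph{Ann. Sci. \'Ecole Norm. Sup.} 40 (2007).
\bibitem{Williamson} J.~Williamson, Flatness and Shipley's algebraicization theorem, \emph{Homology Homotopy Appl.} 23 (2021).
\end{thebibliography}
\end{document}
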